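# The Cohn-Vossen inequality for $Q$-curvature, and complete four-manifolds of nonnegative scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Cohn-Vossen inequality $\int Q\,dv\le 4\pi^2$ for complete noncompact four-manifolds with nonnegative scalar curvature and integrable negative part of $Q$. No conformal flatness is assumed. Equality forces the manifold to be conformal to $\mathbb R^4$, and positivity of the integral forces one end and a finite fundamental group.

## Introduction

On an open surface the Gauss–Bonnet formula survives as an inequality. If $M^2$ is complete and noncompact, and the negative part of its Gauss curvature is integrable, then by the theorems of Cohn-Vossen [CV] and Huber [Hu],

$$\int_{M^2}K\,d\mu\le 2\pi, \tag{0.1}$$

and the integral can be positive only if $M^2$ is a plane. Finding higher-dimensional versions of Cohn-Vossen's theorem is an old problem; see [Y].

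In four dimensions, let $R$, $E$ and $A={\rm Ric}-\frac16Rg$ denote the scalar curvature, the trace-free Ricci tensor and the Schouten tensor. The conformal counterpart of $K$ is

$$Q=\frac1{12}\Big(-\Delta R+\frac14R^2-3|E|^2\Big)=\frac12\sigma_2(A)-\frac1{12}\Delta R .$$

For *closed* manifolds with positive Yamabe constant $Y(g)$, the comparison with surfaces is well understood. Gursky [G-1], [G-2] showed that $\int Q\,dv\le 8\pi^2$, the value for the sphere, and that $\int Q\,dv>0$ implies $b_1=0$. Chang, Gursky and Yang [CGY] showed that $\int Q\,dv>0$ yields a conformal metric of positive Ricci curvature, so that $\pi_1$ is finite.

For *open* manifolds the basic result is due to Chang, Qing and Yang [CQY-1]. If $e^{2w}|dx|^2$ is a complete metric on $\mathbb R^4$ with $Q\in L^1$ and $R\ge0$ near infinity, then $\int Q\,dv\le4\pi^2$, and the deficit is an isoperimetric ratio. There are extensions to several ends, to singular points and to higher dimensions ([CQY-2], [BN], [F]; see also [LX]). In all of them the ends are conformally flat, and the proofs use Euclidean potential theory. Without conformal flatness, Bonnet–Myers theorems under pointwise lower bounds involving $Q$ were recently obtained in [JLW]; see also [L] on the fundamental group.

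The question is therefore whether (0.1) has a four-dimensional form which, like the original, assumes nothing about the structure of the ends. To our knowledge this has remained open. We show that it does.

**Theorem A.** *Let $(M^4,g)$ be complete and noncompact, and assume* (i) *$Y(g)\ge0$,* (ii) *$R\ge0$ outside a compact set, and* (iii) *$\int Q^-dv<\infty$. Then $Q$ is integrable and*

$$\int_M Q\,dv\le4\pi^2. \tag{0.2}$$

*If equality holds, then $(M,g)$ is conformally equivalent to $\mathbb R^4$. If $M$ has more than one end, then $\int_MQ\,dv\le0$.*

Conditions (i) and (ii) hold whenever $R\ge0$. Condition (i) also holds for every conformal metric on $\mathbb R^4$, so (0.2) contains the inequality of [CQY-1]. We impose no condition on the Weyl tensor, the volume growth or the topological type, and $Q$ may change sign.

**Theorem B.** *Let $(M^4,g)$ be complete and noncompact, with $R\ge0$ and $\int Q^-dv<\infty$. If $\int Q\,dv>0$, then $M$ has one end, $\pi_1(M)$ is finite, and*

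$$|\pi_1(M)|\int_MQ\,dv\le4\pi^2 .$$

**Corollary C.** *Let $(M^4,g)$ be complete, with $R\ge0$ and $\int Q^-dv<\infty$.*

(i) *If $\int Q\,dv>4\pi^2$, then $M$ is compact.*

(ii) *If $M$ is noncompact with finite Betti numbers, then $\int Q\,dv\le4\pi^2\max\{\chi(M),0\}$.*

These results concern $Q$, not the full Chern–Gauss–Bonnet integrand. We also do not extend the isoperimetric formula of [CQY-1]; a different lower bound for the deficit appears in (4.1).

The idea we take from [CGY] is to study the total curvature by passing to a conformal metric whose curvature has a *pointwise* sign, and to control the fourth order terms by the positivity of the scalar curvature. Our metric is $uG\,g$, where $u$ and $G$ are positive solutions of the conformal Laplace equation and $G$ is minimal at infinity. It is the geometric mean of two scalar-flat metrics, so its $Q$-curvature is nonpositive. A pole of $G$ contributes exactly $4\pi^2$. Everything then depends on the sign of a third order flux at infinity.

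The difficulty is that a general complete manifold has no cutoff functions with controlled Laplacian, while $Q$ contains $\Delta R$. In [CGY, Lemma 4.2], $\Delta R$ is divided by $R$ and integrated by parts. This produces a favorable term $|\nabla R|^2/R^2$, and the Bochner formula handles what remains. We build this mechanism into the test function, through a small negative power of a quantity which dominates $R$. Lipschitz cutoffs then suffice.

Three other ingredients have earlier sources. The use of the scalar-flat metric $G^2g$ to compute $\int Q$ on closed manifolds is due to Hang and Yang [HY]. The function $\sqrt{uG}$ is familiar from the theory of Hardy inequalities [DFP]. A pair of scalar-flat Weyl structures is used in [WW] to reprove Gursky's theorem.

Section 1 collects the formulas we need. In Section 2 we regularize the equation for $G$ and prove the estimates, and in Section 3 we determine the sign of the flux. Theorem A is proved in Section 4, and Theorem B and Corollary C in Section 5. Section 6 contains examples.

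## 1. Background

Manifolds are smooth and connected, and need not be orientable. Norms, derivatives and integrals refer to $g$, and the volume form is suppressed.

**a. Curvature and the Paneitz operator.** Put $J=R/6$, so that

$${\rm Ric}=E+\tfrac32Jg,\qquad 2Q=\tfrac32J^2-\tfrac12|E|^2-\Delta J. \tag{1.1}$$

The conformal Laplacian is $L=-\Delta+J$. The condition $Y(g)\ge0$ means that $\int\varphi L\varphi\ge0$ for all $\varphi\in C_c^\infty(M)$. The Paneitz operator is $P\theta={\rm div}\,F(\theta)$, where

$$F(\theta)=\nabla\Delta\theta+2\,{\rm Ric}(\nabla\theta)-4J\nabla\theta={\rm div}\,\nabla^2\theta+{\rm Ric}(\nabla\theta)-4J\nabla\theta . \tag{1.2}$$

We will use the fact that a trace-free symmetric tensor $B$ in dimension four satisfies

$$|B(X,X')|\le\tfrac{\sqrt3}{2}|B||X||X'|. \tag{1.3}$$

**b. Conformal changes of metric.** For $\hat g=e^{2\theta}g$ we have

$$e^{2\theta}\hat J=J-\Delta\theta-|\nabla\theta|^2,\qquad 2e^{4\theta}\hat Q=2Q+P\theta .$$

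The trace-free Ricci tensor of $\hat g$ is

$$B(\theta)=E-2(\nabla^2\theta-d\theta\otimes d\theta)^\circ, \tag{1.4}$$

where ${}^\circ$ denotes the trace-free part (see [CGY, §§1–2]). For a positive function $u$ we write $B_u=B(\log u)$.

**Lemma 1.1.** *If $(L+\delta)e^\theta=0$ for a constant $\delta$, then*

$$2Q+\tfrac12|B(\theta)|^2=\tfrac32\delta^2-{\rm div}\big(F(\theta)+2\delta\nabla\theta\big). \tag{1.5}$$

*Proof.* Here $\hat J=-\delta e^{-2\theta}$, so $e^{4\theta}\hat\Delta\hat J={\rm div}(e^{2\theta}\nabla\hat J)=2\delta\Delta\theta$. Now apply (1.1) to $\hat g$. $\square$

In particular, two positive solutions of $Lu=LG=0$ satisfy

$$2Q+\tfrac14\big(|B_u|^2+|B_G|^2\big)=-{\rm div}\,F\big(\tfrac12\log uG\big). \tag{1.6}$$

**c. Positive solutions.** Let $M$ be noncompact. An *exterior region* is a closed subset $N\subset M$ which is a four-dimensional submanifold with compact nonempty boundary, and on which $J\ge0$. We let $\nu$ be the unit normal of $\partial N$ pointing into $N$. The letter $\Omega$ denotes a smooth, connected, relatively compact domain containing $\partial N$.

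A positive solution $G$ of $LG=0$ on $N$, smooth up to the boundary, is *minimal on $N$* if it is the limit, as $\Omega$ exhausts $M$, of the solutions on $N\cap\Omega$ which equal $G$ on $\partial N$ and vanish on $\partial\Omega$.

**Lemma 1.2.** *Assume $Y(g)\ge0$. Let $K$ be a compact smooth domain such that $N=\overline{M\setminus K}$ is an exterior region.*

(i) *There is a positive solution of $Lu=0$ on $M$.*

(ii) *For each interior point $o$ of $K$ there is a positive solution $G$ on $M\setminus\{o\}$ which is minimal on $N$. Either $G$ extends smoothly across $o$, or after scaling $r^2G\to1$ at $o$, where $r={\rm dist}(o,\cdot)$.*

(iii) *If $N$ is the disjoint union of two noncompact exterior regions $N_+$ and $N_-$, there are positive solutions $u_\pm$ on $M$ with $u_-$ minimal on $N_+$ and $u_+$ minimal on $N_-$.*

*Proof.* By strict domain monotonicity, the first Dirichlet eigenvalue of $L$ on each $\Omega\supset K$ is positive. For (i), take the solution on $\Omega$ with boundary value $1$. For (ii), take the Dirichlet Green's function with pole $o$. For (iii), take the solution with boundary value $1$ on $\partial\Omega\cap N_\pm$ and $0$ on $\partial\Omega\cap N_\mp$.

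These functions are positive in $\Omega$. Normalize them at a fixed point other than $o$ and pass to a limit by Harnack's inequality. The convergence is uniform on $\partial N$, so the maximum principle gives the asserted minimality. The alternative in (ii) is Bôcher's theorem on isolated singularities. $\square$

When $r^2G\to1$, rescaling and elliptic estimates give

$$\nabla^j(\log G+2\log r)=o(r^{-j}),\qquad j\ge0. \tag{1.7}$$

The same is true for solutions of $(L+\delta)G=0$. In Euclidean space $\partial_r\Delta(-2\log r)=8r^{-3}$, and therefore

$$\lim_{r\to0}\int_{\partial B_r(o)}\langle F(\log G),\partial_r\rangle=16\pi^2. \tag{1.8}$$

## 2. The regularized equation: *a priori* estimates

Throughout Sections 2 and 3, $(M,g)$ is complete and $N$ is an exterior region. The functions $u$ and $G$ are positive solutions of $Lu=LG=0$ on $N$, smooth up to the boundary, and $G$ is minimal.

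Fix $x_0\in M$. For $0<\delta<1$ let

$$\eta=\min\big\{1,\big(2-\sqrt\delta\,{\rm dist}(x_0,\cdot)\big)^+\big\}. \tag{2.1}$$

Then $|\nabla\eta|^2\le\delta$, and $\eta$ has compact support by completeness. Choose $\Omega_\delta\supset{\rm supp}\,\eta$, and let $G_\delta$ solve

$$(L+\delta)G_\delta=0\ \text{ in }N\cap\Omega_\delta,\qquad G_\delta=G\ \text{ on }\partial N,\qquad G_\delta=0\ \text{ on }N\cap\partial\Omega_\delta .$$

By the maximum principle, $0<G_\delta\le G$. Moreover, for small $\delta$ the function $G_\delta$ dominates the solution of the same problem on any fixed $\Omega$. Since $G$ is minimal, $G_\delta\to G$ smoothly on compact subsets of $N$ as $\delta\to0$.

Fix $0<\varepsilon\le\frac12$, and put $\mu=1-\varepsilon^2$ and $\delta'=\frac{1+\varepsilon}2\delta$. We give $G_\delta$ slightly more weight than $u$, and define

$$w=\tfrac{1-\varepsilon}2\log u+\tfrac{1+\varepsilon}2\log G_\delta,\qquad s=\tfrac12\log(u/G_\delta),$$

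$$p=\nabla w,\qquad H=\nabla^2w,\qquad \xi=\nabla s,$$

$$B=\tfrac{1-\varepsilon}2B_u+\tfrac{1+\varepsilon}2B_{G_\delta},\qquad B'=\tfrac12(B_u-B_{G_\delta}),$$

$$\beta=\tfrac{1-\varepsilon}2|B_u|^2+\tfrac{1+\varepsilon}2|B_{G_\delta}|^2=|B|^2+\mu|B'|^2 .$$

Note that $\nabla\log u=p+(1+\varepsilon)\xi$ and $\nabla\log G_\delta=p-(1-\varepsilon)\xi$. The weighted mean and the difference of the equations for $\log u$ and $\log G_\delta$ are

$$\Delta w+|p|^2+\mu|\xi|^2=J+\delta',\qquad \Delta s=-2\langle p+\varepsilon\xi,\xi\rangle-\tfrac\delta2. \tag{2.2}$$

Treating (1.4) in the same way, and using (2.2) for the traces, we obtain

$${\rm Ric}=B+2H-2p\otimes p-2\mu\,\xi\otimes\xi+\big(2J-\Delta w+\tfrac{\delta'}2\big)g, \tag{2.3}$$

$$\nabla|\xi|^2=-B'\xi+2|\xi|^2(p+\varepsilon\xi)-\tfrac\delta4\xi . \tag{2.4}$$

By Lemma 1.1,

$$2Q+\tfrac12\beta=\tfrac32\delta\delta'-{\rm div}\,F_\delta,\qquad F_\delta=F(w)+2\delta'\nabla\log G_\delta . \tag{2.5}$$

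Finally, let

$$Z=J+\delta'+|p|^2+\mu|\xi|^2,\qquad z=\nabla(\log Z-2\varepsilon s),$$

$$D=|H|^2+\beta+Z|p|^2+\delta^2 .$$

Since $J\ge0$, every term of $Z$ is nonnegative and $Z\ge\delta/2$. By (2.2),

$$Z=2(J+\delta')-\Delta w=\Delta w+2|p|^2+2\mu|\xi|^2. \tag{2.6}$$

Unless we say otherwise, $c$ and $C$ denote positive numerical constants.

Our first estimate takes the place of a volume growth assumption.

**Lemma 2.1.** *Let $0<b\le\varepsilon$ and $f^2=uG_\delta e^{-2bs}$. Then $\int_{N\cap\Omega_\delta}f^2Z$ remains bounded as $\delta\to0$.*

*Proof.* The equations for $u$ and $G_\delta$ give

$${\rm div}(f^2\xi)=-f^2\big(2b|\xi|^2+\tfrac\delta2\big),$$

$${\rm div}(f\nabla f)=|\nabla f|^2+f^2\big(J+\tfrac{1+b}2\delta-(1-b^2)|\xi|^2\big).$$

At $\partial\Omega_\delta$ we have $s\to+\infty$ and $f\to0$. Integrate the first identity over $\{s\le t\}$ for large regular values $t$. The outward flux through $\{s=t\}$ is nonnegative, so

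$$\int f^2\big(2b|\xi|^2+\tfrac\delta2\big)\le\int_{\partial N}f^2|\xi| .$$

Integrate the second identity over $\{f\ge t\}$ for small regular values $t$. The outward flux through $\{f=t\}$ is nonpositive, so

$$\int|\nabla f|^2+Jf^2\le\int f^2|\xi|^2+\int_{\partial N}f|\nabla f| .$$

The integrals over $\partial N$ converge as $\delta\to0$. Since $p=\nabla\log f-(\varepsilon-b)\xi$, the lemma follows. $\square$

The next two estimates are pointwise.

**Lemma 2.2.** *For $-\frac14\le\lambda\le2$, the quantity*

$${\rm I}=|H|^2+\lambda H(p,p)-{\rm Ric}(p,p)+4J|p|^2-2\delta'\langle p,\nabla\log G_\delta\rangle$$

*satisfies ${\rm I}+\frac14\beta\ge c_1D-C\delta^2$, with a numerical constant $c_1>0$.*

*Proof.* Let $T=H+\frac{\lambda-2}2p\otimes p+\frac12|p|^2g$. Then

$$|T|^2=|H|^2+(\lambda-2)H(p,p)+|p|^2\Delta w+\tfrac14(\lambda^2-2\lambda+4)|p|^4 .$$

Substituting (2.3) into ${\rm I}$, we find

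$$\begin{aligned}{\rm I}={}&|T|^2+\big(1+\tfrac\lambda2-\tfrac{\lambda^2}4\big)|p|^4+2J|p|^2+2\mu\langle p,\xi\rangle^2-B(p,p)\\&-\tfrac{\delta'}2|p|^2-2\delta'\langle p,\nabla\log G_\delta\rangle .\end{aligned}$$

The coefficient of $|p|^4$ is at least $\frac{55}{64}$. By (1.3), $B(p,p)\le\frac9{40}|B|^2+\frac56|p|^4$. The last two terms are bounded in absolute value by $C\delta|p|\sqrt Z\le C\delta\sqrt D$. Since $\frac{55}{64}-\frac56>\frac1{40}$,

$${\rm I}+\tfrac14\beta\ge|T|^2+\tfrac1{40}\big(|p|^4+\beta\big)+2J|p|^2-C\delta\sqrt D .$$

On the other hand, $|H|\le|T|+C|p|^2$, so the first identity in (2.6) gives

$$D\le C\big(|T|^2+|p|^4+\beta+J|p|^2+\delta^2\big).$$

The lemma follows from these two inequalities and Young's inequality. $\square$

**Lemma 2.3.** *For $|\lambda|\le2$ we have $|F_\delta-\lambda Hp-Zz|\le C_1\sqrt{ZD}$, with a numerical constant $C_1$.*

*Proof.* Differentiate the second identity in (2.6) and use (2.4):

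$$\nabla\Delta w=\nabla Z-4\varepsilon\mu|\xi|^2\xi-4Hp+2\mu B'\xi-4\mu|\xi|^2p+\tfrac{\mu\delta}2\xi .$$

By (2.6) again, the first two terms on the right equal $Zz+2\varepsilon(\Delta w+2|p|^2)\xi$. Since $|p|+|\xi|\le C\sqrt Z$, every term other than $Zz$ is bounded by $C\sqrt{ZD}$.

By (2.3), $|{\rm Ric}|+J\le C(|B|+|H|+Z)$. Hence the remaining terms of $F_\delta-\lambda Hp$ obey the same bound. $\square$

## 3. The flux at infinity

If $N$ were compact, the divergence theorem applied to (1.6) would give equality in (3.1) below. The result of this section is that the contribution from infinity has a sign.

**Theorem 3.1.** *Let $N$, $u$ and $G$ be as in Section 2, and assume $\int_NQ^-<\infty$. Then*

$$\int_N2Q+\tfrac14\big(|B_u|^2+|B_G|^2\big)\le\int_{\partial N}\big\langle F\big(\tfrac12\log uG\big),\nu\big\rangle . \tag{3.1}$$

*In particular, $Q$, $|B_u|^2$ and $|B_G|^2$ are integrable on $N$.*

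We first construct the test function. Let

$$\Phi(y)=c_0\int_{-\infty}^y e^{2x}(1+e^x)^{-9/4}\,dx,$$

where $c_0$ is chosen so that $\Phi(+\infty)=1$. Then

$$-\tfrac14\le\Phi''/\Phi'\le2,\qquad 0<\Phi'\le2\Phi\le c_0e^{2y}. \tag{3.2}$$

Fix $a\in(0,\frac14]$ with $aC_1^2\le c_1$. On $N\cap\{\eta>0\}$ define

$$y=w-a(\log Z-2\varepsilon s)+\log\eta-\tfrac18\log\delta,$$

$$\phi=\Phi(y),\qquad\psi=\Phi'(y),\qquad\lambda=\Phi''(y)/\Phi'(y).$$

Both $\Phi$ and $\Phi'$ are smooth functions of $e^y\in[0,\infty)$ which vanish at $0$. Thus $\phi$ and $\psi$, extended by zero, are Lipschitz functions with compact support in $N$. Let $f$ be the function of Lemma 2.1 with $b=(1-2a)\varepsilon$. Then

$$e^{2y}=\delta^{-1/4}Z^{-2a}f^2\eta^2\le C\delta^{-3/4}f^2\eta^2. \tag{3.3}$$

**Proposition 3.2.** *Almost everywhere on $N\cap\{\eta>0\}$,*

$$2\phi Q+\tfrac12\big(\phi-\tfrac12\psi\big)\beta+{\rm div}(\phi F_\delta-\psi Hp)\le C\delta^{1/4}f^2Z. \tag{3.4}$$

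*Proof.* Put $\ell=\nabla\log\eta$, so that $\nabla y=p-az+\ell$. By (1.2),

$$\langle p,F(w)\rangle={\rm div}(Hp)-|H|^2+{\rm Ric}(p,p)-4J|p|^2 .$$

Multiply (2.5) by $\phi$, and use $\nabla\phi=\psi\nabla y$ and $\nabla\psi=\lambda\psi\nabla y$. This gives

$$\phi\big(2Q+\tfrac12\beta\big)+{\rm div}(\phi F_\delta-\psi Hp)=\tfrac32\delta\delta'\phi-\psi\,({\rm I}+{\rm II}), \tag{3.5}$$

where ${\rm I}$ is the quantity in Lemma 2.2 and

$${\rm II}=\langle az-\ell,\ F_\delta-\lambda Hp\rangle .$$

By Lemma 2.3 and Young's inequality,

$$\begin{aligned}{\rm II}&\ge aZ|z|^2-aC_1|z|\sqrt{ZD}-Z|z||\ell|-C_1|\ell|\sqrt{ZD}\\&\ge-aC_1^2D-a^{-1}Z|\ell|^2 .\end{aligned}$$

The term $aZ|z|^2$ is what absorbs the gradient of the scalar curvature. By Lemma 2.2 and the choice of $a$,

$${\rm I}+{\rm II}\ge-\tfrac14\beta-C\delta^2-CZ|\ell|^2 .$$

Hence the left-hand side of (3.4) is at most $Ce^{2y}(\delta^2+Z|\ell|^2)$. Now use (3.3), together with $\delta\le2Z$ and $\eta^2|\ell|^2\le\delta$. $\square$

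*Proof of Theorem 3.1.* Integrate (3.4) and apply Lemma 2.1. For fixed $\varepsilon$,

$$\int_N2\phi Q+\tfrac12\big(\phi-\tfrac12\psi\big)\beta\le\int_{\partial N}\langle\phi F_\delta-\psi Hp,\nu\rangle+O(\delta^{1/4}).$$

On a compact subset of $N$, the functions $w$, $s$ and $Z$ stay bounded as $\delta\to0$, and eventually $\eta=1$. Therefore $y\to+\infty$, $\phi\to1$ and $\psi\to0$ locally uniformly.

By (3.2), $0\le\phi\le1$ and $\phi-\frac12\psi\ge0$. We apply dominated convergence to $\phi Q^-$ and Fatou's lemma to the other terms, and obtain

$$\int_N2Q+\tfrac{1-\varepsilon}4|B_u|^2+\tfrac{1+\varepsilon}4|B_G|^2\le\int_{\partial N}\big\langle F\big(\tfrac{1-\varepsilon}2\log u+\tfrac{1+\varepsilon}2\log G\big),\nu\big\rangle .$$

Letting $\varepsilon\to0$ gives (3.1). $\square$

## 4. The inequality and the case of equality

In this section we prove Theorem A. Let $K$ be a compact smooth domain, large enough that $N=\overline{M\setminus K}$ is an exterior region. By Lemma 1.2 and Theorem 3.1, $Q$ is integrable. Inequality (0.2) is contained in the following statement.

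**Proposition 4.1.** *Under the hypotheses of Theorem A, let $u$ be any positive solution of $Lu=0$ on $M$, and let $G$ be as in Lemma 1.2(ii). Then*

$$\int_MQ+\frac18\int_M\big(|B_u|^2+|B_G|^2\big)\le4\pi^2. \tag{4.1}$$

*If $G$ extends smoothly across $o$, the right-hand side may be replaced by $0$.*

*Proof.* Integrate (1.6) over $K\setminus B_r(o)$ and add (3.1). The integrals over $\partial K=\partial N$ cancel. What remains on the right is

$$\int_{\partial B_r(o)}\big\langle F\big(\tfrac12\log uG\big),\partial_r\big\rangle .$$

As $r\to0$ this tends to $8\pi^2$ if $G$ has a pole, by (1.8), and to $0$ otherwise. Divide by $2$. $\square$

**Proposition 4.2.** *Under the same hypotheses, if $M$ has more than one end then $\int_MQ\le0$.*

*Proof.* Choose $K$ so that $N=N_+\sqcup N_-$ with both parts noncompact, and let $u_\pm$ be given by Lemma 1.2(iii). Apply Theorem 3.1 on $N_+$ with $(u,G)=(u_+,u_-)$, and on $N_-$ with $(u,G)=(u_-,u_+)$. The function $\frac12\log uG$ is the same in both cases. Adding the integral of (1.6) over $K$, we obtain

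$$\int_M2Q+\tfrac14\big(|B_{u_+}|^2+|B_{u_-}|^2\big)\le0 .\qquad\square$$

**Proposition 4.3.** *Under the same hypotheses, if $\int_MQ=4\pi^2$ then $(M,g)$ is conformally equivalent to $\mathbb R^4$.*

*Proof.* We may enlarge $K$ to contain any given point. So by Proposition 4.1, $B_u=0$ for every positive solution $u$, and for every $o\in M$ the function $G$ has a pole at $o$ and satisfies $B_G=0$.

Fix $u$, and put $g_0=u^2g$ and $h=u/G$. Both $g_0$ and $h^{-2}g_0$ are Ricci-flat. By (1.4), $\nabla_0^2h=\varphi g_0$ for some function $\varphi$. Taking the divergence gives $4\,d\varphi=d\varphi$, so $\varphi$ is constant.

Near $o$ the function $h$ is comparable to $r^2$ and has constant Laplacian, so it extends smoothly. After scaling, we have for each $o$ a function $h_o$ on $M$ with

$$\nabla_0^2h_o=g_0,\qquad h_o(o)=0,\qquad h_o>0\ \text{ on }M\setminus\{o\}.$$

The vector fields $\nabla_0(h_o-h_{o'})$ are parallel. For $o'$ near $o$ their values at $o$ are $\exp_o^{-1}(o')$, and these span $T_oM$. Taking linear combinations, we obtain four functions with parallel orthonormal gradients. They define a local isometry $x:(M,g_0)\to\mathbb R^4$.

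The functions $h_o$ and $\frac12|x-x(o)|^2$ have the same Hessian and the same first order jet at $o$, so they coincide. Since $h_o$ vanishes only at $o$, the map $x$ is injective.

Suppose that some $q\in\mathbb R^4$ is not in the image. Then $u(1+|x-q|^{-2})$ is a positive solution on $M$. Its tensor $B$ is the trace-free Ricci tensor of the Schwarzschild metric $(1+|x-q|^{-2})^2|dx|^2$, which is not zero. This contradiction shows that $x$ is onto. $\square$

This completes the proof of Theorem A.

## 5. The fundamental group

Theorem A already bounds the degree of finite covers when $\int Q>0$. Infinite covers require a separate argument.

**Theorem 5.1.** *Let $(M^4,g)$ be complete and noncompact, with $R\ge0$ and $\int Q^-<\infty$. If $\pi_1(M)$ is infinite, then $\int_MQ\le0$.*

The plan is to work on the universal cover with a test function which spreads over $k$ sheets but meets only one pole.

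If $R\equiv0$ then $Q\le0$, so we assume $R\not\equiv0$. We normalize Green's functions so that $r^2G\to1$ at the pole. The Dirichlet Green's functions of $L$ then satisfy $\int JG\le4\pi^2$, so they converge to a Green's function on $M$.

Let $\tilde M$ be the universal cover and $\Gamma$ the deck group, and fix $o\in\tilde M$. Let $G^\gamma$ be the minimal Green's function of $L$ on $\tilde M$ with pole $\gamma o$, and let $G$ be the one with pole $o$. By the maximum principle, $\sum_\gamma G^\gamma$ is bounded by the lift of the Green's function of $M$. By Harnack's inequality and elliptic estimates, the series converges locally with all derivatives away from the poles.

Fix an integer $k\ge2$. Since $\Gamma$ is infinite, there is a unique positive function $V$ on $\tilde M$ such that

$$\sum_{\gamma\in\Gamma}\frac{G^\gamma}{G^\gamma+V}=k. \tag{5.1}$$

It is $\Gamma$-invariant. By (1.7), $1/G^\gamma$ is $C^2$ across its pole, so $V$ is $C^2$ by the implicit function theorem.

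**Lemma 5.2.** $LV\ge0$.

*Proof.* It suffices to work away from the poles. Put $t_\gamma=\log(V/G^\gamma)$, $q_\gamma=(1+e^{t_\gamma})^{-1}$ and $c_\gamma=q_\gamma(1-q_\gamma)$. Differentiating (5.1) twice,

$$\sum c_\gamma\nabla t_\gamma=0,\qquad\sum c_\gamma\big(\Delta t_\gamma+(2q_\gamma-1)|\nabla t_\gamma|^2\big)=0 .$$

Since $LG^\gamma=0$,

$$\Delta t_\gamma=-V^{-1}LV-2\langle\nabla\log V,\nabla t_\gamma\rangle+|\nabla t_\gamma|^2 .$$

Hence $V^{-1}LV\sum c_\gamma=2\sum c_\gamma q_\gamma|\nabla t_\gamma|^2\ge0$. $\square$

For the rest of this section, $G_\delta$ is the minimal Green's function of $L+\delta$ on $\tilde M$ with pole $o$. Then $G_\delta\uparrow G$ as $\delta\downarrow0$, and $G$ is bounded outside any neighborhood of $o$. Integrating the equation on an exhaustion gives

$$\delta\int_{\tilde M}G_\delta\le4\pi^2. \tag{5.2}$$

We reuse the notation of Section 2 for this single solution:

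$$p=\nabla\log G_\delta,\qquad B=B_{G_\delta},\qquad Z=J+\delta+|p|^2,\qquad z=\nabla\log Z .$$

Then ${\rm div}\,p+2|p|^2=Z$. By (1.4),

$${\rm Ric}=B+2\nabla p-2p\otimes p+\big(J+|p|^2-\tfrac\delta2\big)g,$$

and consequently

$$F_\delta:=F(\log G_\delta)+2\delta p=Z(z-2p)+2Bp+3\delta p. \tag{5.3}$$

Lift the cutoff (2.1) from $M$ to $\tilde M$, and put $\ell=\nabla\log\eta$ and $\tau=\delta^{1/4}$. We take $\delta$ so small that $\eta=1$ on a fixed neighborhood of $o$. For $a\in(0,\frac14]$ define

$$\Psi=1+\frac{V+\tau}{G_\delta},\qquad\Theta=\tau Z^a\eta^{-8}G_\delta^{-1/2},\qquad\phi=\Psi^{-1}(1+\Theta)^{-1/2},$$

with $\phi=0$ where $\eta=0$. Also let

$$\omega=\frac\Theta{1+\Theta},\qquad e=\nabla\log\Psi,\qquad m=e-\tfrac14\omega p .$$

**Proposition 5.3.** *If $a$ is a sufficiently small numerical constant, then almost everywhere on $\{\eta>0\}$,*

$$2\phi Q+{\rm div}\big(\phi(F_\delta+Zm)\big)\le C\phi\,(\delta^2+|\ell|^4). \tag{5.4}$$

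*Proof.* Put $\kappa=az-8\ell$. Then $\nabla\log\Theta=\kappa-\frac12p$, and

$$n:=-\nabla\log\phi=m+\tfrac12\omega\kappa .$$

By (1.5) and (5.3), the left-hand side of (5.4), divided by $\phi$, equals

$$\begin{aligned}&\tfrac32\delta^2-\tfrac12|B|^2-2B(p,n)-3\delta\langle p,n\rangle\\&\qquad+Z\big(\langle m-n,z\rangle+2\langle n,p\rangle-\langle m,n\rangle+{\rm div}\,m\big).\end{aligned} \tag{5.5}$$

By (1.3), the first line is at most $\frac85Z|n|^2+C\delta^2$.

Lemma 5.2 and $J\ge0$ give $(L+\delta)(V+\tau)\ge0$. Equivalently, $\Delta\Psi+2\langle p,\nabla\Psi\rangle\le0$. Thus ${\rm div}\,e+2\langle p,e\rangle\le-|e|^2$, and

$$\begin{aligned}{\rm div}\,m+2\langle p,m\rangle&\le-|e|^2-\tfrac14\omega Z-\tfrac14\omega(1-\omega)\big\langle\kappa-\tfrac12p,p\big\rangle\\&\le-|e|^2-\tfrac18\omega Z+\tfrac14\omega|\kappa||p| .\end{aligned}$$

We also have $\frac35|m|^2\le\frac9{10}|e|^2+\frac9{80}\omega Z$. Substituting $n=m+\frac12\omega\kappa$, we see that (5.5) is at most

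$$C\delta^2+Z\Big(-\tfrac1{10}|e|^2-\tfrac1{80}\omega Z-\tfrac12\omega\langle\kappa,z\rangle+C\omega|\kappa|\big(|\kappa|+|e|+|p|\big)\Big),$$

where $C$ does not depend on $a$. Since $az=\kappa+8\ell$,

$$-\tfrac12\langle\kappa,z\rangle\le-\tfrac1{4a}|\kappa|^2+\tfrac{16}a|\ell|^2 .$$

For small $a$, Young's inequality now bounds (5.5) by

$$C\delta^2+\omega\big(-\tfrac1{160}Z^2+\tfrac{16}aZ|\ell|^2\big)\le C(\delta^2+|\ell|^4).\qquad\square$$

*Proof of Theorem 5.1.* From the definition of $\phi$ and the bound $Z\ge\delta$,

$$\phi\le\tau^{-1}G_\delta,\qquad\phi\le\tau^{-3/2}\delta^{-1/8}G_\delta^{5/4}\eta^4 .$$

Since $G_\delta$ is uniformly bounded on the support of $\nabla\eta$, (5.2) shows that the right-hand side of (5.4) has integral $O(\delta^{1/2})$.

Fix $\delta$. The vector field $\phi(F_\delta+Zm)$ is locally Lipschitz away from $o$. It is supported in the preimage of a compact subset of $M$, where the geometry is bounded. There, away from $o$, Harnack's inequality and elliptic estimates bound the derivatives of $\log G_\delta$. So the field is $O(G_\delta)$ away from $o$, and hence integrable at infinity. As $\tilde M$ is complete, we may integrate (5.4) against distance cutoffs, and no boundary term arises at infinity.

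At $o$, (1.7) gives $\Theta=O(r^{1-2a})$, $\phi\to1$ and $Zm=o(r^{-3})$. By (1.8),

$$\int_{\tilde M}2\phi Q\le16\pi^2+O(\delta^{1/2}).$$

Now $0\le\phi\le G/(G+V)$, and $\phi\to G/(G+V)$ pointwise as $\delta\to0$. By (5.1), the translates of $G/(G+V)$ under $\Gamma$ add up to $k$. Since $Q\in L^1(M)$ by Theorem A, dominated convergence yields

$$2k\int_MQ\le16\pi^2 .$$

As $k$ is arbitrary, $\int_MQ\le0$. $\square$

*Proof of Theorem B.* By Theorem A, $M$ has one end, and by Theorem 5.1, $\pi_1(M)$ is finite. The universal cover therefore satisfies the hypotheses of Theorem A, and its total $Q$-curvature is $|\pi_1(M)|\int_MQ$. $\square$

*Proof of Corollary C.* Part (i) is immediate from Theorem A. For (ii) we may assume $\int Q>0$. Then $\tilde M$ is a finite cover, and it has one end by Theorem A. Since it is simply connected, $H_3(\tilde M;\mathbb R)\cong H^1_c(\tilde M;\mathbb R)=0$. By transfer, $b_1(M)=b_3(M)=0$. Hence $\chi(M)=1+b_2(M)\ge1$, and (0.2) applies. $\square$

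## 6. Examples

We close by showing that the constants in Theorem A are sharp and that hypotheses (i) and (ii) are both needed.

**Sharpness.** For $0\le\alpha\le1$, the metric $g_\alpha=(1+|x|^2)^{-\alpha}|dx|^2$ on $\mathbb R^4$ is complete, has $R\ge0$, and satisfies $\int Q=4\pi^2\alpha$. Thus equality occurs in (0.2). The cylinder $\mathbb R\times S^3$ has two ends and $Q\equiv0$.

**Examples which are not conformally flat.** Let $(M_0,g_0)$ be closed with positive scalar curvature, and let $G$ be the Green's function of $L$ with pole $o$. The metric $g=Gg_0$ on $M_0\setminus\{o\}$ is complete and has positive scalar curvature. By (1.5) and (1.8), its $Q$-curvature is integrable and

$$\int Q\,dv=\int Q_0\,dv_0-4\pi^2 .$$

For the standard metrics on $\mathbb{CP}^2$ and $S^2\times S^2$ this gives $2\pi^2$ and $\frac43\pi^2$. Applied to this construction, Theorem A recovers the inequality $\int Q_0\,dv_0\le8\pi^2$ of [G-2].

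**The hypotheses.** For every $\alpha$, the metric $e^{2|x|^2}g_\alpha$ is complete. It satisfies (i) and (iii), and $\int Q=4\pi^2\alpha$ because $|x|^2$ is biharmonic. So (ii) cannot be dropped.

Next, let $M_0$ be a closed hyperbolic four-manifold. Remove a point and change the metric conformally near it to obtain a Euclidean end. Then (ii) and (iii) hold, while $\int Q=4\pi^2\chi(M_0)-8\pi^2$ can be arbitrarily large. So (i) cannot be dropped.

**Many ends.** On a surface, each additional end lowers the bound in (0.1) by $2\pi$. In four dimensions this stops after the second end. Let $X^3$ be $\mathbb R^3$ with $k-1$ points $x_i$ removed, equipped with the metric $(1+\sum|x-x_i|^{-1})^4|dx|^2$. It is complete and scalar-flat, with $k$ asymptotically flat ends. The product of $X^3$ with a circle of length $l$ has $R=0$ and

$$\int Q=-\frac l4\int_{X^3}|{\rm Ric}|^2 ,$$

which tends to $0$ with $l$. The bound $\int Q\le0$ is therefore optimal for every number of ends $k\ge2$.
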